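\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Counting real plane curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We extend Welschinger's count of real rational plane curves to every genus. Given a generic conjugation-invariant set of $3d-1+g$ points, we count with signs the dividing curves of degree $d$ and genus $g$ through these points whose real circles satisfy a parity condition. We add explicit corrections, built from the indices of the real points with respect to curves through the remaining points, and prove that the result does not depend on the configuration. If no point is real, there are no corrections, and we obtain lower bounds for the number of real curves of positive genus. We show that these bounds are sharp for the curves they count, and determine exactly when they are non-zero. In particular, real irreducible curves of degree $d$ and genus $g\le (d-3)^2/4-4$ pass through any generic collection of $(3d-1+g)/2$ pairs of conjugate points.
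\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}
Finitely many irreducible plane curves of degree $d$ and genus $g$ pass through $3d-1+g$ generic points. Over $\CC$ their number was computed for all $d$ and $g$ by L.~Caporaso and J.~Harris \cite{CH}. Over $\RR$ the number depends on the points. For $g=0$, J.-Y.~Welschinger \cite{W1} showed that it becomes constant when a curve $C$ is counted with the sign $(-1)^{m(C)}$, where $m(C)$ is the number of solitary nodes. This gives lower bounds valid for every generic configuration.

Almost at once I.~Itenberg, V.~Kharlamov and E.~Shustin \cite[Theorem 3.1]{IKS} found that the same count is not invariant in positive genus. The invariants of positive genus found since then require a different setting. Shustin \cite{Sh} treats del Pezzo surfaces with disconnected real part, and places the $g+1$ real circles of a curve on different components. Itenberg and Shustin \cite{IS} treat genus at most two with tangency conditions along a toric boundary, whose quadrants keep the circles apart. Shustin and U.~Sinichkin \cite{SS} allow any genus, but stay near the tropical limit with all non-real points on the toric boundary; they also show that their count is not invariant without the last restriction. J.~Solomon \cite{So} allows any genus but fixes the conformal structure of the curve. In complex dimension three there are theories in all genera \cite{GZ,NZ,ES,SZ}. For the original problem in the plane, no invariant count of positive genus seems to be known.

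S.~Lanzat and M.~Polyak \cite{LP} met a related difficulty when counting rational curves tangent to an immersed curve $\Gamma$. Their signed count jumps, but the jumps are accounted for by the indices of finitely many points with respect to $\Gamma$. We show that indices also account for the jumps in positive genus. The role of $\Gamma$ is now played by the real algebraic curves themselves, and the indices enter quadratically.

\subsection{Motivation}\label{sub:motivation}
Consider first genus one. A real elliptic curve through $3d$ points carries a line bundle $M$ of degree zero, given by these points minus three hyperplane sections. Welschinger's count jumps when $M$ acquires a section. This cannot happen if the curve has two real circles and $M$ is non-orientable on both, since a section would then have two zeros. It is therefore natural to count only such curves.

Their signed number still jumps, namely when the $3d$ points lie on a rational curve $C$ and the elliptic curves acquire an extra node. The jump is a signed count of certain self-crossings of $\RR C$. It turns out to be a sum of indices of the real points of the configuration with respect to $\RR C$. When a point crosses a curve, the square of its index changes by twice the mean index. So the jump can be cancelled by squares of indices, and if there are no real points there is nothing to cancel.

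The case $d=2$ is a toy model in which only the corrections remain. Take six generic points in $\RR\PP^2$. Let $I$ be the number of those lying inside the conic through the other five. Two disjoint pairs of points span two lines; let $S$ be the number of such pairs of lines, out of $45$, that do not separate the remaining two points. For a convex hexagon close to a conic, $I=3$ and $S=27$. For the six axes of an icosahedron, $I=6$ and $S=30$. Theorem \ref{thm:main} below says in this case that always
$$S-I=24.$$

\subsection{Main results and the structure of the paper}
We construct an invariant count in every degree and genus, for any number of real points (Theorem \ref{thm:main} and Corollary \ref{cor:connected}). In genus zero it is Welschinger's invariant. For configurations without real points it splits into invariants which are plain signed counts of irreducible curves (Theorem \ref{thm:imaginary}). We determine which of these vanish, prove that the resulting lower bounds are sharp, and estimate their growth (Theorem \ref{thm:values}).

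The simplest case needs no new signs. Among the real curves of genus $g$ through $(3d-1+g)/2$ conjugate pairs, take those having $g+1$ real circles, all non-contractible in $\RR\PP^2$. Their count with Welschinger's signs is invariant. It is non-zero whenever $g\le d-5$, and equals $4^{d-2}$ for $g=d-5$. For example, at least $256$ real elliptic sextics pass through any nine generic conjugate pairs.

When real points are present, the corrections have both signs. In that case we obtain an invariant but no lower bound, and we do not compute the invariant in general.

Several ideas come from earlier work. A parity condition of the above kind appears in \cite{Sh}. Our sign is an explicit version, for line bundles, of the orientations of determinant lines used in \cite{So,GZ}. Cancelling the smoothing of a real node against a topological correction is the mechanism of \cite{W3,ES}, where the corrections involve links in a $3$-manifold. The index in $\RR\PP^2$ is due to O.~Viro \cite{Vi}. The degeneration in Section \ref{sec:bounds} is an algebraic form of the one Welschinger \cite{W2} used to prove sharpness in genus zero; see also \cite{BP}.

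Section \ref{sec:statement} contains the definitions and statements. Invariance is proved in Section \ref{sec:proof}, and the lower bounds are studied in Section \ref{sec:bounds}.

\section{The statement of the main results}\label{sec:statement}

\subsection{Curves and points in general position}
A \emph{configuration} $\cP$ consists of $r$ points of $\RR\PP^2$ and $s$ pairs of conjugate non-real points, all distinct. Put $n=r+2s$. Configurations with given $r,s$ form a connected manifold of dimension $2n$, Zariski dense in $(\CC\PP^2)^n$.

Let $C$ be a reduced plane curve of degree $d$, with normalization $\nu:\wC\to C$ and with components $C_i$ of geometric genera $g_i$. Put $\chi(C)=\sum(1-g_i)$. By Zariski's theorem \cite{Z}, a family of such curves with given $d$ and $\chi$ has dimension at most $3d-\chi$, and in case of equality its general member is nodal. We call $C$ \emph{rigid through} $Q\subset\cP$ if $Q\subset C$ and $|Q|=3d-\chi(C)$. Given points $Q$ on $\wC$, set
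$$M=\nu^*K_{\PP^2}(Q),\qquad N=K_{\wC}\otimes\nu^*K_{\PP^2}^{-1}.$$
If $\nu$ is an immersion, $N$ is its normal bundle. We have $H^1(N)=0$, and $N(-Q)$ is Serre dual to $M$. We shall often use the following elementary fact.

\begin{itemize}
\item[(G)] If $L$ is a line bundle on an irreducible curve, then no non-zero section of $L$ vanishes at $h^0(L)$ general points.
\end{itemize}

For $\cP$ in general position there are finitely many rigid curves of degree $d$ through each $Q\subset \cP$. They are nodal, are smooth at $Q$, and miss $\cP\minus Q$. Each component is rigid through the points it contains, so $M$ has degree $g_i-1$ on $\wC_i$. By (G), $H^0(M)=0$.

A smooth connected real curve is \emph{dividing} if its real part cuts it into two halves. We call $C$ \emph{oriented} if each $\wC_i$ is real and dividing, and a half of each is chosen. The components of $\RR\wC$ are the \emph{circles} of $C$. They are oriented as the boundary of the chosen halves, and their number is $h(C)$. An irreducible dividing curve has \emph{type} $(\gamma,h)$ if its half has genus $\gamma$ and $h$ boundary circles. Then $g=2\gamma+h-1$.

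A circle is \emph{odd} if $M$ is non-orientable on it, and \emph{even} otherwise. Thus an odd circle is either contractible in $\RR\PP^2$ and carries an odd number of points of $Q$, or is non-contractible and carries an even number. The curve is \emph{odd} if all its circles are.

\subsection{Signs of curves and indices of points}\label{sub:signs}
Let $S$ be a smooth connected dividing curve of genus $g$, with half $\Sigma$ of genus $\gamma$ and circles $b_1,\dots,b_h$. Let $M$ be a real line bundle of degree $g-1$, non-orientable on every circle, with $H^0(M)=0$. We define a sign $\vartheta(S,M)$.

Choose $x_0\in b_1$. Up to a factor, $M(x_0)$ has one non-zero section. Its divisor $D$ is real, has degree $g$ and does not contain $x_0$. The degree of $D$ is even on $b_1$ and odd on the other circles. Let $\Omega$ be the space of real holomorphic differentials on $S$, and $\Omega_D$ the space of real sections of $K_S|_D$. As $H^0(K_S-D)=0$, restriction is an isomorphism
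\begin{equation}\label{eq:res}
\Omega\longrightarrow\Omega_D.
\end{equation}
Both spaces have natural orientations.

\begin{itemize}
\item The map $\omega\mapsto[\operatorname{Re}\omega]$ identifies $\Omega$ with $H^1(\Sigma;\RR)$. We orient it by the dual of a basis $b_2,\dots,b_h,\alpha_1,\beta_1,\dots,\alpha_\gamma,\beta_\gamma$ of $H_1(\Sigma)$, where the $\alpha_k,\beta_k$ are the standard cycles on the handles, with $\alpha_k\cdot\beta_k=-1$.
\item The space $\Omega_D$ has a summand for each point of $D$ in the closed half $\Sigma$. At an interior point we use the complex orientation. At a real point of multiplicity $k$ we use the basis $du,u\,du,\dots,u^{k-1}du$, where $u$ is a real coordinate increasing along the circle. We list the real points on $b_1$ in order, starting from $x_0$, and then those on $b_2,\dots,b_h$, each in cyclic order. The starting points on $b_2,\dots,b_h$ do not matter, since the degree of $D$ there is odd.
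\end{itemize}

Let $\vartheta(S,M)=\pm1$ be the sign of the determinant of \eqref{eq:res}. By Lemma \ref{lem:sign} below, it is independent of all choices and equals $1$ if $\gamma=0$. The \emph{sign} of an odd oriented rigid curve is
$$\eps(C)=(-1)^{m(C)}\prod_i\vartheta(\wC_i,M).$$

Next let $b$ be an oriented closed curve in $\RR\PP^2$, let $p\notin b$, and let $o$ be a local orientation at $p$. Lift $p$ to the point $\tilde p\in S^2$ at which the standard orientation induces $o$. The \emph{index} $\ind_{p,o}(b)\in\frac12\mathbb Z$ is half the intersection number of the full preimage of $b$ with a path from $-\tilde p$ to $\tilde p$. We normalize it to increase by $1$ when $p$ crosses $b$ from right to left. It changes sign with $o$, and for an affine curve it is the usual index. For an oriented curve $C$, let $\ind_{p,o}(C)$ be the sum over its circles. Its square $\ind_p(C)^2$ does not depend on $o$.

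\subsection{The main theorems}

\begin{thm}\label{thm:main}
Let $\cP$ be in general position. Put
\begin{equation}\label{eq:Z}
Z_d(\cP)=\sum_{(Q,C)}\eps(C)\,2^{(h(C)-\chi(C))/2}\prod_{p\in\cP\minus Q}\bigl(-\ind_p(C)^2\bigr).
\end{equation}
Here $Q$ runs over the subsets of $\cP$ containing all non-real points, and $C$ over the odd oriented curves of degree $d$, possibly reducible, which are rigid through $Q$. Then $Z_d(\cP)$ depends only on $d$, $r$ and $s$.
\end{thm}

To isolate irreducible curves, expand each $\ind_p(C)^2$ as $\sum_{i,j}\ind_{p,o}(C_i)\ind_{p,o}(C_j)$. Every resulting term of \eqref{eq:Z} defines a graph, with a vertex for each component $C_i$ and an edge $ij$ for each $p\in\cP\minus Q$. Write $n=3d-1+g$, and let $W_{d,g}(\cP)$ be half the sum of the terms whose graph is connected. In such a term, $g$ is the sum of the $g_i$ and of the first Betti number of the graph. The terms without edges count irreducible curves of genus $g$ through all of $\cP$. The others are corrections.

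\begin{cor}\label{cor:connected}
The number $W_{d,g}(\cP)$ depends only on $d$, $r$ and $s$. For $g=0$ it is Welschinger's invariant.
\end{cor}

\begin{proof}
The weights in \eqref{eq:Z} are multiplicative over the connected components of the graph. Hence $Z_d(\cP)-2W_{d,g}(\cP)$ is a polynomial in the numbers $W$ of proper subconfigurations, and the first claim follows by induction on $n$. For $g=0$ the graphs are trees. A term whose graph has a vertex of valence one changes sign when the orientation of that component is reversed. So only the irreducible rational curves remain. They are odd because $\deg M=-1$, and each has two orientations.
\end{proof}

Without real points, a circle is odd exactly when it is non-contractible. In this case each type can be counted separately.

\begin{thm}\label{thm:imaginary}
Let $g=2\gamma+h-1$ with $\gamma\ge0$, $h\ge1$ and $d\equiv h \pmod 2$. Let $\cP$ consist of $(3d-1+g)/2$ conjugate pairs in general position. Put
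$$W_d(\gamma,h)=\sum_C\eps(C),$$
where $C$ runs over the irreducible dividing curves of degree $d$ and type $(\gamma,h)$ through $\cP$, all of whose circles are non-contractible. Then $W_d(\gamma,h)$ does not depend on $\cP$.
\end{thm}

\begin{thm}\label{thm:values}
Let $d\ge2$, and write $d-h=4a+2e$ with $a\in\mathbb Z$ and $e\in\{0,1\}$.
\begin{enumerate}
\item[(i)] There is a generic $\cP$ for which all curves in Theorem \ref{thm:imaginary} have the same sign. Thus the lower bound $|W_d(\gamma,h)|$ for their number is sharp.
\item[(ii)] $W_d(\gamma,h)\ne0$ if and only if $a\ge1$ and
$$\gamma\le(a-1)(2a+h+2e-1)+e.$$
\item[(iii)] $W_d(0,d-4)=4^{d-2}$ for $d\ge5$.
\item[(iv)] For fixed $\gamma$ and $h$, $\ \log|W_d(\gamma,h)|\ge\frac32\,d\log d-O(d)$.
\end{enumerate}
\end{thm}

For $d=5$, part (iii) gives $64$, the known Welschinger invariant of quintics through seven conjugate pairs \cite{ABL}.

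\begin{cor}
Let $g\ge0$ and let $3d-1+g$ be even. If $g\le d-5$ or $g\le(d-3)^2/4-4$, then a real irreducible curve of degree $d$ and genus $g$ passes through any generic collection of $(3d-1+g)/2$ conjugate pairs.
\end{cor}

\begin{proof}
If $g\le d-5$, take $\gamma=0$ and $h=g+1$. Otherwise $d\ge7$ and $g\ge3$. Take $h\in\{1,2,3,4\}$ congruent to $d$ modulo $4$, and $\gamma=(g-h+1)/2$. The inequality in (ii) then reads $4g\le(d-3)^2-(h-1)^2-4$, and it holds.
\end{proof}

\subsection{The case of genus one}
For $g=1$, only curves with $\gamma=0$ occur, so the signs are Welschinger's. The invariant is
$$W_{d,1}=2\sum_{C'}(-1)^{m(C')}-\sum_{p}\sum_{C}(-1)^{m(C)}\ind_p(C)^2+\cdots.$$
Here $C'$ runs over the elliptic curves through $\cP$ with two odd circles, $p$ over the real points of $\cP$, and $C$ over the real rational curves through $\cP\minus\{p\}$. The dots stand for the terms whose graph is a cycle of two or more rational curves. For six real points and $d=2$, formula \eqref{eq:Z} gives $Z_2=2(S-I)$, in the notation of Subsection \ref{sub:motivation}.

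\subsection{The idea of the proof}
We move $\cP$ along a generic path. The sign $\eps$ is designed so that nothing changes when a curve acquires a cusp or $M$ acquires a section. The remaining wall consists of configurations in which some curve $C$ passes through one point too many. Such a curve contributes to the jump only if it has exactly one even circle $b$. There is then a natural choice of local orientations of $\RR\PP^2$ along $b$, which is reversed at each point of $\cP$. We follow the index of a point running once around $b$. Its changes at the crossings give the jump in the number of curves, and its changes at the points of $\cP$ give the jump in the corrections. The total change is zero.

\section{The proof of invariance}\label{sec:proof}

\subsection{Properties of the sign}

\begin{lem}\label{lem:sign}
The sign $\vartheta(S,M)$ is locally constant in families. It does not depend on $x_0$, on the numbering of the circles, or on the half. It equals $1$ if $\gamma=0$.
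\end{lem}

\begin{proof}
\emph{Continuity.} Near a real point of $D$, the corresponding summand of $\Omega_D$ is $\RR[u]/(f)$ for a monic polynomial $f$, oriented by the monomials. If $f=f_1f_2$ with coprime factors, the map to $\RR[u]/(f_1)\oplus\RR[u]/(f_2)$ has determinant $\prod(z_2-z_1)$, where $z_i$ runs over the roots of $f_i$. This is positive if the real roots of $f_1$ precede those of $f_2$. For a quadratic $f$ with a root $z$ in the upper half-plane, evaluation at $z$ has determinant $\operatorname{Im}z>0$. So the orientation of $\Omega_D$ is continuous in $D$, as long as $D$ avoids $x_0$. Hence $\vartheta$ is locally constant in $(S,M,x_0)$.

\emph{Numbering.} A permutation of $b_2,\dots,b_h$ changes both orientations by its sign. It remains to compare the signs $\vartheta_1$ and $\vartheta_2$ defined by general base points $x_1\in b_1$ and $x_2\in b_2$. Let $\psi_j$ be a real non-zero section of $M(x_j)$, with divisor $D_j$. Regard $\psi_\lambda=\psi_1+\lambda\psi_2$, for $0<\lambda<\infty$, as a section of $M(x_1+x_2)$. Its divisor $D_\lambda$ avoids $x_1$ and $x_2$. Orient $\Omega_{D_\lambda}$ as before, starting from $x_1$ on $b_1$ and from $x_2$ on $b_2$. By the residue theorem there is an exact sequence
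$$0\to\Omega\to\Omega_{D_\lambda}\xrightarrow{\ \rho\ }\RR\to0,\qquad \rho(\omega)=\sum_{z\in D_\lambda}\Res_z\frac{\psi_2\,\omega}{\psi_\lambda}.$$
Orient $\Omega$ using $b_2,b_3,\dots$. A vector with $\rho>0$ followed by a positive basis of $\Omega$ is a basis of $\Omega_{D_\lambda}$, whose sign $\kappa$ is independent of $\lambda$.

As $\lambda\to0$, we have $D_\lambda\to D_1+x_2$. Let $z$ be the point near $x_2$, and $u$ a positive coordinate centered at $x_2$. On the summand at $z$ we have $\rho(du)=-\frac{d}{d\lambda}u(z)$, of sign $-\sgn u(z)$. The point $z$ is first or last on $b_2$ according to the sign of $u(z)$, so moving it to the front of the list contributes $\sgn u(z)$. Thus $\kappa=-\vartheta_1$.

As $\lambda\to\infty$, we have $D_\lambda\to D_2+x_1$. For the point $z$ near $x_1$, $\rho(du)$ now has sign $+\sgn u(z)$. Also, replacing $b_2$ by $b_1=-b_2-\dots-b_h$ reverses the orientation of $\Omega$. Thus $\kappa=-\vartheta_2$, and $\vartheta_1=\vartheta_2$.

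\emph{The half.} Changing the half multiplies the orientation of $\Omega$ by $(-1)^{h-1+\gamma}$. Let $D$ have degree $k_j$ on $b_j$ and $k$ in the interior of $\Sigma$. The orientation of $\Omega_D$ is multiplied by $(-1)^{\sum k_j}(-1)^{k+\sum\lfloor k_j/2\rfloor}$. This is the same sign, since $\sum k_j\equiv h-1 \pmod 2$ and $k+\sum\lfloor k_j/2\rfloor=\gamma$.

\emph{The case $\gamma=0$.} Here $g=h-1$, so $D$ has one point on each of $b_2,\dots,b_h$. A real differential has an even number of zeros on each circle, so it cannot vanish at a point of each of these $g$ circles without being zero. Hence the determinant of \eqref{eq:res} has constant sign on $b_2\times\dots\times b_h$. Its integral over this torus is the determinant of the periods, which is positive.
\end{proof}

\subsection{The discriminant}
We use the theorem of S.~Diaz and J.~Harris \cite[Section 1]{DH}: the general member of a $(3d+g-2)$-dimensional family of irreducible plane curves of degree $d$ and genus $g$ is nodal, or has, besides nodes, exactly one ordinary cusp, tacnode or ordinary triple point.

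\begin{lem}\label{lem:walls}
A generic path $\cP(t)$ of configurations is in general position except at finitely many moments. At such a moment the rigid curves of degree $d$ have finitely many limits. Let $C$ be a limit of curves with invariant $\chi$ which are rigid through $Q$. Then $C$ is reduced, and one of the following holds.
\begin{enumerate}
\item[(a)] $\chi(C)=\chi$, the map $\nu$ is an immersion, and $h^0(M)\le1$.
\item[(b)] $\chi(C)=\chi$, the singularities of $C$ are nodes and one ordinary cusp, and the points $Q$ are general on $C$.
\item[(c)] $\chi(C)=\chi+1$, the curve $C$ is nodal, and the points $Q$ are general on $C$.
\item[(d)] $\chi(C)=\chi$, the curve $C$ is nodal, it contains exactly one point $p\in\cP\minus Q$, and the points $Q\cup\{p\}$ are general on $C$.
\end{enumerate}
In cases (a)--(c), $C$ misses $\cP\minus Q$. In cases (c) and (d), one component carries one point too many, and the others are rigid.
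\end{lem}

\begin{proof}
Let $\cV$ be the closure of the variety of nodal curves with given $d$ and $\chi$. The variety of pairs $(C,\cP)$ with $C\in\cV$ and $Q\subset C$ has dimension $2n$. Keep only its components which dominate $(\CC\PP^2)^n$. A generic real path avoids any given complex subvariety of codimension two in $(\CC\PP^2)^n$, and meets any given hypersurface transversally, at finitely many smooth points. So the only non-general pairs which occur are general points of divisors mapping onto hypersurfaces. In particular, $C$ is general in a subvariety of $\cV$ of codimension at most one.

Suppose that irreducible curves of degree $d_0$ and genus $g_0$ degenerate to a curve whose support has degree $d'$ and $k$ components, of genera $g_j$. The stable limit is connected, so $\sum g_j\le g_0$. By Zariski's theorem such limits depend on at most $3d'+\sum g_j-k$ parameters. So non-reduced limits have codimension at least three. A reduced limit with larger $\chi$ occurs in codimension one only if $\chi$ grows by one and the curve is nodal. Coincidence of two components has codimension at least two.

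Together with the theorem of Diaz and Harris, this describes $C$. If one component is special, the others are general and hence transversal to it. If $C$ lies in a divisor of $\cV$, the points are general on it; when $\chi(C)=\chi$, (G) then gives $H^0(M)=0$. If $C$ is general in $\cV$, then either we are in case (d), or all but at most one of the points of $Q$ are general on $C$, and $h^0(M)\le1$ by (G).

Finally, a component carrying too few points would move with $\cP$ fixed. The divisor would then not map onto a hypersurface.
\end{proof}

Let $t=0$ be one of these moments. We must show that the total contribution to \eqref{eq:Z} is the same for small $t<0$ and $t>0$.

\subsection{Immersed and cuspidal limits}

\begin{prop}\label{prop:ab}
The curves tending to a limit of type (a) or (b) contribute equally for $t<0$ and $t>0$.
\end{prop}

\begin{proof}
In both cases the normalizations, with their marked points and halves, converge to $\wC$. So the type, the parities of the circles and the indices are the same for all nearby curves. We may treat the components separately, and assume $C$ irreducible.

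(a) Since $H^1(N)=0$, the real marked immersions near $\nu$ form a manifold of dimension $2|Q|$. The parity of $m$ is constant on it, being the intersection number modulo $2$ of the open half with $\RR\PP^2$. The Jacobian $J$ of the evaluation map at the marked points is, up to a unit, the determinant of $H^0(N)\to N|_Q$. If $H^0(M)=0$, the evaluation map is a local diffeomorphism, and Lemma \ref{lem:sign} applies.

Let $h^0(M)=1$. For general $x_0\in b_1$ we have $h^0(M(x_0))=1$, and the divisor $D$ has $x_0$ as a simple point. For nearby immersions, $D$ has one point $z$ near $x_0$, and \eqref{eq:res} remains an isomorphism. Let $u$ be a positive coordinate centered at $x_0$. The point $z$ is first or last on $b_1$ according to the sign of $u(z)$, and the rest of $D$ has odd degree on $b_1$. So $\vartheta=\pm\sgn u(z)$, with a constant sign $\pm$.

Up to a unit, $u(z)$ is the determinant of $H^0(M(x_0))\to M(x_0)|_{x_0}$. By Serre duality, this map and the transpose of $H^0(N)\to N|_Q$ are square presentations of the same sheaf, the first direct image of $M$. Their determinants therefore differ by a unit. Thus $\eps=\pm\sgn J$, and the signed count on either side is the local degree of the evaluation map, up to this constant sign.

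(b) By (G), $H^0(M)=0$. Let $C$ have $\delta$ singular points. The forms of degree $d$ vanishing at them, modulo the equation of $C$, constitute $H^0(N)$. So $H^0(N(-Q))=0$ says that evaluation at the singular points identifies with $\RR^\delta$ the tangent space at $C$ to the linear system of curves through $Q$.

Write the versal deformation of the cusp as $y^2=x^3+c_1x+c_0$. Then $c_0$ and the smoothing parameters of the nodes are local coordinates on the linear system through $Q(t)$. Set the smoothing parameters to zero, so that $c_1=c_1(t,c_0)$. The curves of the required genus are given by $(c_1,c_0)=(-3u^2,2u^3)$, that is, by
$$c_1(t,2u^3)+3u^2=0.$$
For $t\ne0$ we have $c_1(t,0)\ne0$. So there are either no small solutions, or two of opposite signs. The cusp becomes a crossing for $u>0$ and a solitary node for $u<0$. The two curves have the same $\vartheta$ by Lemma \ref{lem:sign}, and their contributions cancel.
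\end{proof}

\subsection{Curves through one point too many}
An \emph{excess pair} is an oriented nodal curve $C$ with a subset $Q\subset\cP(0)\cap C$, containing all non-real points, such that $|Q|=3d-\chi(C)+1$ and exactly one circle $b$ is even. We first check that all remaining limits of the curves in \eqref{eq:Z} give excess pairs.

In case (d), we add the point $p$ to $Q$. The circle through $p$ becomes even, and the others stay odd.

In case (c), one node of $C$ is smoothed, and this node is real. Smoothing a solitary node either gives a non-dividing curve, or creates a small circle without marked points, which is even. So the node is a crossing, $C$ inherits an orientation, and the smoothing respects it. Such a smoothing either merges two circles or splits one, and parities add. For the result to be odd, $C$ must have exactly one even circle, and the crossing must lie on it.

Fix an excess pair $(C,Q)$. The number of circles on $\wC_i$ has the parity of $g_i+1$, and the number of odd ones has the parity of the degree of $M$ on $\wC_i$. Hence $b$ lies on the component $C_1$ carrying the extra point. The space $H^0(M)$ is spanned by a real section $\eta$, supported on $\wC_1$. We view $\eta$ as a $2$-form on $\PP^2$, defined along $\wC_1$, with poles at $Q$. By its \emph{zeros} we mean its zeros on $\wC_1$ as a section of $M$.

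The points are general on $C$, so (G) and duality give the following.
\begin{itemize}
\item No zero of $\eta$ lies in $Q$ or over a node. (Apply (G) to $N$, and to $N(x)$ with $x$ over a node.)
\item If $x\in\wC_1$ and $y$ lie over the same node $q$, then $\lambda=\eta(y)/\eta(x)\ne1$. (If $y\in\wC_1$, apply (G) to the dualizing sheaf, twisted by $K_{\PP^2}^{-1}$, of $\wC_1$ with $x$ and $y$ glued. Otherwise $\lambda=0$.)
\end{itemize}
The second property says that $M$ has no sections on the curve $C_q$ obtained from $\wC$ by gluing $x$ to $y$.

For a normal field $\mathbf v$, the contraction $\iota_{\mathbf v}\eta$ restricts to a meromorphic $1$-form on $\wC_1$. Let $\dot p$ denote the velocity of $p(t)$ at $t=0$, and put
$$\ell=\sum_{p\in Q}\Res_p\iota_{\dot p}\eta.$$
By the residue theorem, $\ell=0$ is the equation of the tangent hyperplane to the wall. The path is transversal to the wall, so we may choose $\eta$ with $\ell>0$.

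For $x\in b$ not a zero of $\eta$, let $\vartheta(x)$ be the product of $\vartheta(\wC_1,M(-x))$ and the signs $\vartheta$ of the other components. With $x$ as base point, the divisor in \eqref{eq:res} is $\dv\eta$, which has even degree on $b$. So $\vartheta(x)$ changes by $(-1)^k$ when $x$ passes a zero of order $k$. The $2$-form $\eta(x)$ defines a local orientation $o_\eta(x)$ of $\RR\PP^2$. Put
$$o(x)=\vartheta(x)\,o_\eta(x).$$
Then \emph{$o(x)$ extends continuously across the zeros of $\eta$, and is reversed at each point of $Q\cap b$.}

\begin{lem}\label{lem:glue}
Let $x\in b$ and $y$ lie over a crossing $q$. Let $C'$ be a nearby marked curve obtained by smoothing $q$ compatibly with the orientation, keeping the other nodes. Then $C'$ is odd if and only if either $y\notin b$, or $y\in b$ and $o(y)=-o(x)$. In that case
$$\eps(C')=(-1)^{m(C)}\,\vartheta(x)\,\sgn(1-\lambda).$$
\end{lem}

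\begin{proof}
If $y\notin b$, an even and an odd circle merge into an odd one. If $y\in b$, let $D'$ and $D''$ be the parts of $\dv\eta$ on the arcs from $x$ to $y$ and from $y$ to $x$. Their degrees have the same parity. The two new circles are odd exactly when $(-1)^{\deg D'}\lambda<0$. Since $o(y)=(-1)^{\deg D'}\sgn(\lambda)\,o(x)$, this proves the first claim.

Clearly $m(C')=m(C)$. We compute $\vartheta$ in the limit, on $C_q$. This is legitimate because $H^0(C_q,M)=0$ and the divisors below avoid the node. Differentials on $\wC'$ converge to sections of the dualizing sheaf of $C_q$.

\emph{Case 1: $y$ lies on another component $\wC_2$.} Take the merged circle as the first one, with $x_0\in\wC_2$ near $y$. The section of $M(x_0)$ on $\wC_2$, with divisor $D_2$, does not vanish at $y$. It extends to $\wC_1$ as a multiple of $\eta$. Thus $D=\dv\eta+D_2$, and \eqref{eq:res} is the direct sum of the maps for $(\wC_1,M(-x))$ and $(\wC_2,M)$. Both parts of $D$ have even degree on the merged circle, so the orientations are the product orientations. The product of the signs $\vartheta$ for $C'$ is therefore $\vartheta(x)$, as required for $\lambda=0$.

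In the other cases $y\in\wC_1$, so $\lambda\ne0$, and we may ignore the other components. Let $u,u'$ be positive coordinates centered at $x,y$. The smoothing is $uu'=-\tau$ with $\tau>0$; it attaches a band to the half $\Sigma$ of $\wC_1$. Take $x_0$ at $u=\xi$, with $\xi<0$ small and $\tau\ll\xi^2$.

The section of $M(x_0)$ on $C_q$ is $\eta+c\psi$, where $\psi/\eta=(u-\xi)^{-1}+O(1)$ near $x$. Equality of its values at $x$ and $y$ gives $c=\xi(1-\lambda)+O(\xi^2)$. So $D$ consists of points close to $\dv\eta$ and of one point $z$ with
$$u(z)=\xi\lambda+O(\xi^2).$$

Let $\omega_0$ be a real differential with residues $1$ at $x$ and $-1$ at $y$. Let $\omega_1,\omega_2,\dots$ be a positive basis of $\Omega$ for $\wC_1$, with $b$ as the first circle. The value of $\omega_0$ at $z$ is large and has sign $-\sgn\lambda$; all other entries of \eqref{eq:res} are bounded. So if $z$ is listed first, followed by $\dv\eta$ in its order from $x$, the determinant in the basis $\omega_0,\omega_1,\dots$ has sign
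\begin{equation}\label{eq:reference}
-\sgn(\lambda)\,\vartheta(x).
\end{equation}
Let $\beta$ be a cycle in the new half which crosses the band once, from the side of $y$ to the side of $x$. As $\tau\to0$, the period of $\operatorname{Re}\omega_0$ on $\beta$ tends to $+\infty$, and the other periods stay bounded. So $\omega_0,\omega_1,\dots$ is oriented like the dual of $\beta$ followed by the chosen basis of $H_1(\Sigma)$.

\emph{Case 2: $y\in b$.} The first new circle contains $x_0$ and $D''$. The second contains $D'$ and can be taken as $\beta$. So the basis $\omega_0,\omega_1,\dots$ is positive. The degrees of $D'$ and $D''$ are odd for $\lambda>0$ and even for $\lambda<0$. We compare the prescribed order with $(z,D',D'')$:
$$\begin{array}{c|c|c|c}
 &\text{order}&\text{sign of the permutation}&\vartheta(C')/\vartheta(x)\\ \hline
\lambda<0&D'',z,D'&+&+\\
0<\lambda<1&z,D'',D'&-&+\\
\lambda>1&D'',z,D'&+&-
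\end{array}$$
The last column is obtained using \eqref{eq:reference}, and equals $\sgn(1-\lambda)$.

\emph{Case 3: $y$ lies on another circle $b_2$ of $\wC_1$.} The new half has one more handle, spanned by $\beta$ and $b_2$, with $\beta\cdot b_2=+1$. So the basis $\omega_0,\omega_1,\dots$ is negative. Let $D'$ and $D''$ now be the parts of $\dv\eta$ on $b$ and on $b_2$; their degrees are even and odd respectively. We get
$$\begin{array}{c|c|c|c}
 &\text{order}&\text{sign of the permutation}&\vartheta(C')/\vartheta(x)\\ \hline
\lambda<0&D'',z,D'&-&+\\
0<\lambda<1&z,D'',D'&+&+\\
\lambda>1&D'',D',z&-&-
\end{array}$$
Again the last column is $\sgn(1-\lambda)$.
\end{proof}

For $x\in b$ and $y\ne x$ over a crossing, let $\sigma(x,y)=\pm1$ be the sign, with respect to $o(x)$, of the frame formed by the positive tangent vectors at $x$ and at $y$. For $p\in Q\cap b$ and a circle $b'$ of $C$, let $J_p(b')$ be the index of $p$ with respect to $b'$, taken with the orientation $o$ just after $p$. If $b'=b$, we take the mean of the values on the two sides of $b$. Put $J_p=\sum_{b'}J_p(b')$.

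\begin{lem}\label{lem:jumps}
Consider the change, from $t<0$ to $t>0$, in the signed counts near $(C,Q)$.
\begin{enumerate}
\item[(i)] A crossing whose smoothing is odd changes the sum of the signs $\eps$ by $-(-1)^{m(C)}\sigma(x,y)$.
\item[(ii)] For $p\in Q\cap b$, there is a unique curve $C_t$ near $C$, rigid through $(Q\minus\{p\})(t)$. The quantity $-\eps(C_t)\ind_{p(t)}(C_t)^2$ changes by $2(-1)^{m(C)}J_p$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $F$ be the equation of $C$. The curves near $C$ which keep all nodes except possibly $q$ form a smooth variety. Its tangent space consists of the sections of the dualizing sheaf of $C_q$ twisted by $K_{\PP^2}^{-1}$. Since $H^0(C_q,M)=0$, exactly one such curve $F+tG+O(t^2)=0$ passes through $Q(t)$. Its normal velocity $\mathbf v$ satisfies $dF(\mathbf v)=-G$. It has poles only at $x$ and $y$, and agrees with the normal component of $\dot p$ at each $p\in Q$.

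Choose real coordinates $X,Y$ at $q$, increasing along the branches of $x$ and $y$ respectively. Dividing by a unit, we may assume $F=XY$ locally. Write $\eta=\phi\,dX\wedge dY$. On the branch of $x$ we have $\mathbf v=-(G/X)\partial_Y$ and $\iota_{\mathbf v}\eta=\phi\,G\,dX/X$. On the branch of $y$ we have $\iota_{\mathbf v}\eta=-\phi\,G\,dY/Y$. The residue theorem gives
$$\ell+\phi(x)(1-\lambda)\,G(q)=0.$$
The smoothing respects the orientation when $tG(q)>0$, that is, when
$$\sgn t=-\sgn\phi(x)\,\sgn(1-\lambda).$$
Multiply this by the sign in Lemma \ref{lem:glue}, and use $\sigma(x,y)=\vartheta(x)\sgn\phi(x)$.

(ii) The curve $C_t$ exists and is unique because $H^0(M(-p))=0$. Its sign is $(-1)^{m(C)}\vartheta(p)$. Its normal velocity $\mathbf v$ is holomorphic, so the residue theorem gives $\Res_p\iota_{\dot p-\mathbf v}\eta=\ell>0$.

Choose coordinates at $p$ in which $b$ is the positively oriented $X$-axis and $\eta=(1/X+O(1))\,dX\wedge dY$. Then $dX\wedge dY$ is the orientation $o_\eta$ just after $p$. The residue above is minus the $Y$-component of $\dot p-\mathbf v$. So, for this orientation, $p(t)$ crosses $C_t$ from left to right. Its index passes from $j+\frac12$ to $j-\frac12$, where $j=\vartheta(p)J_p$. Hence $-\ind^2$ changes by $2j$, which proves the claim.
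\end{proof}

\begin{lem}\label{lem:index}
For every circle $b'$ of $C$, including $b'=b$,
$$\sum_{(x,y)}\sigma(x,y)=2\sum_{p\in Q\cap b}J_p(b'),$$
where the first sum is over ordered pairs of distinct points $x\in b$, $y\in b'$ with $\nu(x)=\nu(y)$.
\end{lem}

\begin{proof}
Let $x$ run once around $b$, and follow $\ind_{\nu(x),o(x)}(b')$, using mean values if $b'=b$. At a crossing with $b'$ it changes by $-\sigma(x,y)$. At a point $p\in Q\cap b$ the orientation $o$ is reversed, and the index changes from $-J_p(b')$ to $J_p(b')$. Elsewhere it is locally constant. The total change is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:ab}, it suffices to show that the curves near each excess pair $(C,Q)$ produce no jump. Put
$$w=(-1)^{m(C)}\,2^{(h(C)-\chi(C))/2}\prod_{p\in\cP\minus Q}\bigl(-\ind_p(C)^2\bigr).$$
A smoothing which respects the orientation does not change the indices of the points of $\cP\minus Q$, and it lowers $\chi$ by one. If it merges two circles, the power of $2$ is unchanged, and by Lemma \ref{lem:jumps}(i) the jump is $-w\,\sigma(x,y)$.

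If it splits $b$, the power of $2$ is doubled. The jump is then $-2w\,\sigma(x,y)$ if $o(y)=-o(x)$, and zero otherwise. In both cases this equals $-w\,(\sigma(x,y)+\sigma(y,x))$.

Adding the jumps from Lemma \ref{lem:jumps}(ii), we obtain the total
$$w\Bigl(-\sum_{x\in b,\ y}\sigma(x,y)+2\sum_{p\in Q\cap b}J_p\Bigr).$$
This vanishes by Lemma \ref{lem:index}, summed over $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imaginary}]
Limits of types (a) and (b) preserve the type $(\gamma,h)$, and limits of type (d) do not occur. For an excess pair, whether a smoothing is irreducible, and its type if so, depend only on the circle $b'$ containing $y$. The smoothings with a given $b'$ change the signed count by a constant multiple of $\sum_{x\in b,\,y\in b'}\sigma(x,y)$. There are no real points, so this sum is zero by Lemma \ref{lem:index}.
\end{proof}

\section{Lower bounds}\label{sec:bounds}

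In this section $r=0$, and we prove Theorem \ref{thm:values}.

\subsection{Points near a conic without real points}
Let $E\subset\PP^2$ be a smooth real conic without real points. Let $\cX$ be the blow-up of $\PP^2\times\CC$ along $E\times\{0\}$. Its fiber over $t\ne0$ is $\PP^2$. Its fiber over $0$ is $\PP\cup_E\FF$, where $\PP\cong\PP^2$, and $\FF$ is a Hirzebruch surface without real points in which $E^2=-4$.

A curve $A\subset\FF$ has \emph{class} $(a,b)$ if it has degree $a$ over $E$ and $A\cdot E=b$. Then
$$-(K_\FF+E)\cdot A=6a+b,\qquad p_a(A)=(a-1)(2a+b-1).$$
We use the following results of R.~Vakil \cite{Va}. Irreducible curves $A\ne E$ of class $(a,b)$ and geometric genus $g'$, whose normalization has $k$ points over $E$, depend on at most
$$n(A)=6a+b+g'-1+k$$
parameters; note that $n(A)\ge1$. Those passing through $6a+2b+g'-1$ general points are immersed, and meet $E$ transversally in $b$ distinct points. Denote their number by $N_{g'}(a,b)$.

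Choose $s=(3d-1+g)/2$ general conjugate pairs $\cP(0)$ in $\FF\minus E$. Extend them to conjugate pairs of local sections of $\cX$, so that $\cP(t)$ is in general position for small real $t\ne0$.

\begin{lem}\label{lem:limit}
Let $f:S_0\to\cX$ be a stable limit, as $t\to0$, of marked normalizations of irreducible curves of degree $d$ and genus $g$ through $\cP(t)$. Then $S_0=B\cup R$, with the following properties.
\begin{enumerate}
\item[(i)] $B$ is smooth and maps birationally onto a curve in $\FF$ not containing $E$. The points of $B$ over $E$ are those of $B\cap R$.
\item[(ii)] Each connected component $R_j$ of $R$ is a tree of rational curves. One of them maps isomorphically onto a line in $\PP$, and any others are contracted to points of $E$. The orders of contact of $B$ with $E$ at the points of $R_j$ add up to two.
\item[(iii)] The bundle $M_0=f^*K_\cX(\cP)$ has no sections.
\end{enumerate}
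\end{lem}

\begin{proof}
Let $R$ be the union of the components mapped into $\PP$, and $B$ the union of the others. Let $d_j$ be the degree of the image of $R_j$ in $\PP$. The nearby curves miss the divisor $\PP$, and $\mathcal O(\PP)|_\PP=\mathcal O(-E)$. Apply the argument principle to the equation of $\PP$ in a neighborhood of $R_j$. It shows that the orders of contact of $B$ with $E$ at the points of $R_j$ add up to $2d_j$. In the same way, every point of $B$ over $E$ lies on $R$. Since $S_0$ is connected and $B$ is not empty, $d_j\ge1$.

So $f_*B$ has class $(a,b)$ with $b=2\sum d_j$ and $d=2a+\sum d_j$. Put $k=|B\cap R|$. Computing the arithmetic genus of $S_0$, we obtain
\begin{equation}\label{eq:count}
n=3d-1+g=\bigl[6a+b-\chi(\mathcal O_B)+k\bigr]+\sum_j\bigl(d_j+p_a(R_j)-1\bigr).
\end{equation}
The last sum is non-negative.

Let $A_i$ be the distinct images of the non-contracted components of $B$. They contain all $n$ points of $\cP(0)$, so $\sum n(A_i)\ge n$. On the other hand, the bracket in \eqref{eq:count} is at least $\sum n(A_i)$. It is strictly larger if some $A_i$ is covered more than once, or if non-contracted components of $B$ form a node. It is also strictly larger if $B$ has contracted components. Indeed, a maximal connected contracted subcurve of genus $p_a$, attached at $l\ge1$ points, adds $p_a-1+l$. It carries at most one marked point, so $p_a=0$ and $l=1$ would violate stability.

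Hence all these inequalities are equalities. This gives (i), and also $d_j=1$ and $p_a(R_j)=0$. By stability, a maximal connected contracted subcurve of $R_j$ meets $B$, so it lies over $E$. This gives (ii).

The bundle $M_0$ has degree $-1$ on each line and $0$ on the contracted components, so its sections vanish on $R$. Let $B_i$ be the component over $A_i$. By the equalities above, it carries exactly $n(A_i)$ marked points, and they are general on it. The bundle $M_0|_{B_i}(-B_i\cap R)$ has Euler characteristic zero. It is Serre dual to $L(-\cP\cap B_i)$, where $L=K_{B_i}(B_i\cap R)\otimes f^*K_\cX^{-1}$ is non-special with $h^0(L)=n(A_i)$. So it has no sections by (G). This gives (iii).
\end{proof}

Suppose now that the curves are real and dividing, of type $(\gamma,h)$. All nodes of $S_0$ lie over $E$, so none is real. Each circle therefore converges smoothly to the real part of a line in $\PP$. This line meets $E$ in two conjugate points, with one simple branch of $B$ attached at each. The half converges to the union of $h$ half-lines and a connected nodal curve $T$ of arithmetic genus $\gamma$. Each half-line is attached to $T$ at one point.

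\begin{proof}[Proof of Theorem \ref{thm:values}(i)]
By compactness, for small $t$ every curve $C$ of type $(\gamma,h)$ through $\cP(t)$ is close to such a limit. Its circles are embedded and non-contractible, so any two cross an odd number of times. The total number of nodes is $\delta=\binom{d-1}2-g$, and non-real nodes come in pairs. Hence
\begin{equation}\label{eq:mass}
m(C)\equiv\delta-\tbinom h2\pmod 2.
\end{equation}

It remains to see that $\vartheta$ is the same for all these curves. Consider all abstract pairs $(S_0,M_0)$ of the following form. The curve $S_0$ consists of a connected nodal curve $T$ of arithmetic genus $\gamma$, its conjugate, and $h$ real lines joining smooth points $z_1,\dots,z_h\in T$ to their conjugates. The bundle $M_0$ is real, has degree $-1$ on the lines, and has no cohomology.

Deformations of such a pair are unobstructed. No node is real, so the singular curves have codimension two in the space of real deformations. By Lemma \ref{lem:sign}, $\vartheta$ takes a single value on the nearby smooth curves, and this value is a locally constant function of $(S_0,M_0)$.

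Every pair deforms to one with $T$ smooth. The pairs with $T$ smooth form a connected family. They are given by $(T,z_1,\dots,z_h)$, by the bundle $M_0|_T(-\sum z_j)$ of degree $\gamma-1$ outside the theta divisor, and by $h$ gluing constants in $\CC^*$. So the value of $\vartheta$ depends only on $\gamma$ and $h$.
\end{proof}

\subsection{Construction of curves}
Choose one point from each pair of $\cP(0)$. Recall that $d-h=4a+2e$, and assume $a\ge1$. We construct $T$ through the $s$ chosen points in one of three ways.

\begin{enumerate}
\item[(1)] If $e=0$, take the normalization of a curve of class $(a,h)$ and genus $\gamma$.
\item[(2)] If $e=1$, take the fiber of $\FF$ through one point, and the normalization of a curve of class $(a,h+1)$ and genus $\gamma$ through the others. Join a point of the latter over $E$ to the fiber by a line in $\PP$.
\item[(3)] If $e=1$ and $\gamma\ge1$, take the normalization of a curve of class $(a,h+2)$ and genus $\gamma-1$. Join two of its points over $E$ by a line in $\PP$.
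\end{enumerate}

In each case the number of points is the right one, $T$ has arithmetic genus $\gamma$, and $h$ points of $T$ over $E$ remain free. Join each of them to its conjugate by a real line, and add the conjugate of $T$. This gives a real map $f:S_0\to\cX$.

\begin{lem}\label{lem:smooth}
For small real $t\ne0$, the map $f$ deforms to a unique curve through $\cP(t)$. This curve is real, dividing of type $(\gamma,h)$, and has non-contractible circles.
\end{lem}

\begin{proof}
Locally, $f$ embeds $S_0$ as a Cartier divisor in the central fiber. Near a node there are coordinates $(z,w,\zeta)$ on $\cX$ with $t=zw$, in which this divisor is $\zeta=0$. So $f$ deforms locally to the nearby fibers, with its nodes smoothed.

The normal bundle is $N_0=\omega_{S_0}\otimes f^*K_\cX^{-1}$. The obstruction to extending a deformation through the sections to the next order in $t$ lies in $H^1(N_0(-\cP))$, and the extensions form a torsor under $H^0(N_0(-\cP))$. This bundle is Serre dual to $M_0$, so both groups vanish, as in Lemma \ref{lem:limit}(iii).

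Thus the space of stable maps through the sections is \'etale over the $t$-line at $f$. The deformation is real by uniqueness. Its half is a smoothing of $T$ with $h$ discs attached, and its circles are close to lines.
\end{proof}

To count the curves in $\FF$ we use the floor diagram formula of E.~Brugall\'e and G.~Mikhalkin \cite{BM}. A \emph{floor diagram} is a connected oriented graph without oriented cycles, with $a$ vertices, first Betti number $g'$, and positive integer weights on the edges. It has $4a+b$ incoming and $b$ outgoing unbounded edges, all of weight one. At each vertex the incoming weight exceeds the outgoing weight by $4$. A \emph{marking} is a total order on the vertices and edges compatible with the orientation. Then $N_{g'}(a,b)$ is the sum, over marked diagrams up to isomorphism, of the product of the squared weights.

\begin{lem}\label{lem:floor}
Let $a,b\ge1$. Then $N_{g'}(a,b)>0$ for $0\le g'\le(a-1)(2a+b-1)$. For fixed $g'$ and $b$, we have $\log N_{g'}(a,b)\ge6a\log a-O(a)$.
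\end{lem}

\begin{proof}
Take a chain of vertices $v_1\to\dots\to v_a$, with all outgoing unbounded edges at $v_a$. If all incoming unbounded edges are at $v_1$, the bounded edges have weights $b+4j$ for $1\le j<a$. Splitting them into parallel edges gives every genus up to $\sum_j(b+4j-1)=(a-1)(2a+b-1)$.

For the second claim put $c=\lfloor a/2\rfloor$. Attach eight incoming edges to each of $v_1,\dots,v_c$, and the remaining ones, at most $b+4$ in number, to $v_1$. The $j$-th edge of the chain then has weight at least $4\min(j,a-j)$. Split the $c$-th edge into $g'+1$ parallel edges. The product of the squared weights is at least $((c-1)!)^4$.

Placing the incoming unbounded edges first, in any order, gives at least
$$\frac{(4a+b)!}{(b+12)!\,(8!)^c}$$
markings. The logarithm of the product of these two numbers is $6a\log a-O(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}(ii)--(iv)]
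By part (i), $|W_d(\gamma,h)|$ is the number of curves of type $(\gamma,h)$ through $\cP(t)$, for small $t$. By Lemma \ref{lem:smooth} it is at least $N_\gamma(a,h)$ if $e=0$. If $e=1$, it is at least $N_\gamma(a,h+1)$, and for $\gamma\ge1$ at least $N_{\gamma-1}(a,h+2)$. Lemma \ref{lem:floor} now gives (iv) and the sufficiency in (ii).

For the necessity, consider a limit $T$. Suppose it contains $l$ of the trees $R_j$. Its part in $\FF$ is the normalization of a reduced curve $A$ of class $(a',h+2l)$, with $d=4a'+h+2l$. Each tree is attached at no more than two points, so
$$\gamma\le p_a(A)+l=(a'-1)(2a'+h+2l-1)+l.$$
For $a'=0$ this forces $h=1$, $l=0$ and $d=1$, which is excluded. So $1\le a'\le a$. Replacing $(a',l)$ by $(a'-1,l+2)$ lowers the right-hand side by $h+2l+1$. It is therefore largest for $(a',l)=(a,e)$, which proves (ii).

If $h=d-4$, then $a'=1$ and $l=0$. Every limit is then given by construction (1), and deforms uniquely. There is one curve of class $(1,h)$ through $s=2h+5$ general points. There are $2^s$ ways to choose a point from each pair, and opposite choices give the same real curve. So we get $2^{s-1}=4^{d-2}$ curves. For them $\vartheta=1$, and $m(C)\equiv\delta-\binom h2=2h+4$ is even by \eqref{eq:mass}. This proves (iii).
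\end{proof}

\end{document}
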